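\documentclass[10pt,onecolumn]{IEEEtran}
\usepackage{times,amssymb,amsmath,amsfonts}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}

\newcommand{\cC}{{\mathcal C}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\bfQ}{{\bf Q}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\zz}{{\mathbb Z}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\TV}{TV}

\begin{document}
\sloppy
\title{Nonlinear cyclic codes, group codes, and lower bounds for local testing}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Babai, Shpilka, and \v Stefankovi\v c proved that asymptotically good linear cyclic codes cannot be tested with a bounded
number of queries. We settle the same question for arbitrary cyclic codes, which may be nonlinear. Over a fixed alphabet, every
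tester for a cyclic code of length $n$, constant rate, and constant relative distance makes $\Omega((\log\log n)^{1/3})$ queries,
even if it is adaptive and has two-sided error. The bound holds for all abelian groups. A bounded number of queries is also
impossible for quasi-cyclic codes of index $o(\log n)$ and for codes over solvable groups of bounded derived length.
These results follow from a property of all good locally testable codes, which we prove by an entropy argument.
We also construct good nonlinear cyclic codes that are testable with $O(\log n)$ queries, and others that are defined by
constraints of bounded size, which is impossible for linear codes.
\end{abstract}

\section{Introduction}
A code is locally testable if a few randomly chosen symbols of a word suffice to tell codewords from words that are far from the
code. The systematic study of such codes began in \cite{GS}. In this paper a {\em code} is any subset $\cC\subset\Sigma^\Omega$,
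where $\Sigma$ is an alphabet of size $q\ge2$ and $\Omega$ is a set of $n$ coordinates. We write $d(\cdot,\cdot)$ for the Hamming
distance and $\Aut(\cC)$ for the group of permutations of $\Omega$ that preserve $\cC$. A code is {\em cyclic} if $\Omega=\zz_n$
and the cyclic shift lies in $\Aut(\cC)$.

\vspace*{.05in}
\begin{definition}[LTC]\label{def:LTC}
Fix $q$, numbers $R,\delta\in(0,1]$, and a number $\eps$ with $0<\eps<\delta/2$.
A {\em tester} for $\cC$ with $r\ge1$ queries is a randomized algorithm that reads at most $r$ symbols of a word $w\in\Sigma^\Omega$,
possibly adaptively, and satisfies
\begin{align*}
 \Pr(w\text{ is accepted})&\ge 2/3\quad\text{if } w\in\cC,\\
 \Pr(w\text{ is rejected})&\ge 2/3\quad\text{if } d(w,\cC)\ge\eps n.
\end{align*}
We call $\cC$ an {\em $(n,r)$ LTC} if $|\cC|\ge q^{Rn}$, the minimum distance of $\cC$ is at least $\delta n$, and $\cC$ has a
tester with $r$ queries.
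\end{definition}
\vspace*{.05in}

Unless stated otherwise, constants depend only on $q,R,\delta,\eps$, and logarithms are to the base 2. The usual testers, which
never reject a codeword and reject far words with constant probability, satisfy this definition after a constant number of repetitions.
Some upper bound on $\eps$ is necessary, because the second condition is empty once $\eps n$ exceeds the covering radius.
A family of codes is {\em good} if its rate and relative distance are bounded away from zero.

Babai, Shpilka, and \v Stefankovi\v c \cite{BSS} showed that no good family of {\em linear} cyclic codes over a fixed finite field is
testable with a bounded number of queries. Their proof uses Galois theory, cyclotomy, and diophantine approximation, and it
does not apply to nonlinear codes. For such codes the question has a different character. It is not known whether good linear cyclic
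codes exist at all, but nonlinear cyclic codes attain the Gilbert--Varshamov bound \cite{HLSY}. Good codes that are testable with a
bounded number of queries also exist \cite{DELLM,PK}. The problem is whether one code can have both properties.

We show that it cannot. Suppose that an abelian group of automorphisms of an $(n,r)$ LTC acts freely on the coordinates and has
$b$ orbits. We prove in Theorem~\ref{thm:abelian} that
\begin{equation}\label{eq:main}
 \log n\le b\,2^{K_1r^3}
\end{equation}
for a constant $K_1$. Cyclic codes are the case $b=1$, and for them \eqref{eq:main} gives $r=\Omega((\log\log n)^{1/3})$.
We obtain similar conclusions for solvable groups of bounded derived length and for primitive groups.
All of them come from Theorem~\ref{thm:structure}, which makes no assumption of symmetry. It attaches to an LTC a graph
of bounded out-degree that is invariant under $\Aut(\cC)$ and cannot be cut into small pieces.

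The result of \cite{BSS} remains true if far words are only required to be rejected with positive probability. In
Section~\ref{sec:constr} we show that this stronger statement is false for nonlinear codes, so the soundness of the tester has to
enter our proof quantitatively. We also show there that $O(\log n)$ queries suffice for some good cyclic codes. We do not determine
the exact order of the number of queries, and we make no claim about the existence of good linear cyclic codes.

Apart from \cite{BSS}, the closest work on symmetric codes is by Kaufman and Wigderson \cite{KW}. They consider good linear codes
whose parity checks are generated from one constraint by a solvable group of bounded derived length, and prove that this
constraint cannot have bounded weight. This excludes the natural tester for such codes. Our results exclude all testers and need no
linearity, although for solvable groups we assume that the action is free. For the much larger affine groups, bounds on the size of LTCs
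were proved in \cite{BenS} for linear codes and in \cite{BG} for nonlinear ones.

Our method is closest to that of Dinur and Kaufman \cite{DK} on dense testers; see also \cite{BV}. From \cite{DK} we take the idea of
fixing a small random set of coordinates and then forming a hybrid of two codewords that agree on it. That paper treats unweighted testers
with three queries, or very dense testers with more queries, in which all but one of the symbols of a test determine the last one.
To handle arbitrary testers, we replace determination by approximate conditional independence. The telescoping of entropies that
we use for this is the pinning argument of \cite{Mon,RT}.

\section{Testers and their query sets}\label{sec:testers}

We first bring the tester of an $(n,r)$ LTC $\cC$ to a convenient form. Throughout the paper we put
$$
 \rho=\delta/2-\eps\in(0,1/2).
$$
Repeating the tester a constant number of times and taking the majority, we make both error probabilities at most $\rho/32$.
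We may assume that the new tester makes exactly $t=O(r)$ queries, with repetitions allowed. Before running it, we permute the
coordinates by a uniformly random element of $\Aut(\cC)$. This does not change distances to $\cC$, so the error bounds remain valid.

The tester is now a random decision tree $\cT$ of depth $t$. For $a\in\Sigma^t$ let $Q(\cT,a)\subset\Omega$ be the set of coordinates
that $\cT$ reads when the successive answers are $a_1,\dots,a_t$. Let
$$
 \bfQ=Q(\cT,a),\qquad a\in\Sigma^t\text{ uniform and independent of }\cT.
$$
Then $1\le|\bfQ|\le t$, and the distribution of $\bfQ$ is invariant under $\Aut(\cC)$.

Let $W$ and $X$ be random words independent of $\cT$. For a fixed set $Q$, denote by $\TV(W_Q,X_Q)$ the total variation distance between
the distributions of their restrictions to $Q$. Whether a word produces the answers $a$ in the tree $\cT$ depends only on its restriction
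to $Q(\cT,a)$. Summing over the $q^t$ values of $a$, we obtain
\begin{equation}\label{eq:tv}
 |\Pr(W\text{ is rejected})-\Pr(X\text{ is rejected})|\le q^t\,\E_{\bfQ}\TV(W_\bfQ,X_\bfQ).
\end{equation}

For $U\subset\Omega$ let $p(U)=\Pr(U\subset\bfQ)$. Let $\tau\in(0,1)$ be a parameter, to be chosen in \eqref{eq:param}.
Define the {\em neighborhood} of a coordinate $x$ by
\begin{equation}\label{eq:N}
 N(x)=\{y\in\Omega:\ p(\{x,y\})\ge\tau^t p(\{x\})\}
\end{equation}
if $p(\{x\})>0$, and by $N(x)=\{x\}$ otherwise. Clearly $x\in N(x)$, and $N(gx)=gN(x)$ for all $g\in\Aut(\cC)$. Since
$\sum_y p(\{x,y\})\le t\,p(\{x\})$, we also have
\begin{equation}\label{eq:deg}
 |N(x)|\le t\tau^{-t}.
\end{equation}

The next lemma splits a query set into parts that are often read together. It is a greedy decomposition of the kind used in the study of
spread families \cite{ALWZ,KZ}.

\begin{lemma}\label{lemma:clusters}
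Every set $Q$ with $\Pr(\bfQ=Q)>0$ has an ordered partition into nonempty sets $U_1,\dots,U_k$ such that for every $i$:

(a) $U_i\subset N(x)$ for some $x\in\Omega$;

(b) $p(U_i\cup\{y\})<\tau p(U_i)$ for all $y\in V_i:=U_{i+1}\cup\dots\cup U_k$.
\end{lemma}
\begin{IEEEproof}
Suppose that $U_1,\dots,U_{i-1}$ have been chosen and do not cover $Q$. Pick an unused $x\in Q$ and put $U=\{x\}$. As long as some unused
$y\in Q\backslash U$ satisfies $p(U\cup\{y\})\ge\tau p(U)$, add it to $U$. Let $U_i$ be the resulting set. The stopping rule gives (b). For
$y\in U_i$ we have $p(\{x,y\})\ge p(U_i)\ge\tau^tp(\{x\})>0$, which gives (a).
\end{IEEEproof}

We fix one such partition for every $Q$. We call $U_1,\dots,U_k$ the {\em clusters} of $Q$, and $V_i$ the {\em tail} of the cluster $U_i$.

\section{Locally testable codes of positive rate}\label{sec:structure}

We say that a partition {\em splits} a set if the set meets more than one block. The following theorem says that the neighborhoods of
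an LTC cannot be kept intact by a random partition into small blocks.

\smallskip
\begin{theorem}\label{thm:structure}
Let $\beta=\rho^2/2$. There is a constant $K\ge1$ with the following property. For every $(n,r)$ LTC $\cC$ with $n\ge4/R$ there
are sets $N(x)\subset\Omega$, $x\in\Omega$, such that

(a) $x\in N(x)$ and $|N(x)|\le2^{Kr^3}$ for all $x$;

(b) $N(gx)=gN(x)$ for all $x$ and all $g\in\Aut(\cC)$;

(c) for every random partition $\Pi$ of $\Omega$ into blocks of size at most $\beta n$, there is a coordinate $x$ with
$$
 \Pr(\Pi\text{ splits }N(x))>2^{-Kr}.
$$
\end{theorem}
\smallskip

The sets are those defined in \eqref{eq:N}. We will use a partition that violates (c) to build a random word that is often far from the code
(Lemma~\ref{lemma:far}) and yet looks like a codeword to the tester (Lemma~\ref{lemma:fool}). The proof of the theorem is completed at the
end of the section. The facts about entropy that we need are listed in Appendix A.

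Let $h=t\log q$, and choose the parameters in the following order:
\begin{equation}\label{eq:param}
 \gamma=\frac{\rho}{16q^t},\qquad J=\Big\lceil\frac{4th}{\gamma^2}\Big\rceil,\qquad \theta=\frac R{8J},\qquad
 L=\lceil\theta^{-t}\ln J\rceil,\qquad \tau=(2^t\,tJL^2)^{-2}.
\end{equation}
By a {\em $\theta$-random set} we mean a subset of $\Omega$ that contains each coordinate independently with probability $\theta$.
The first lemma compares it with a small random set that is unlikely to contain any given coordinate. Its proof uses disjoint copies
of the small set, as in the sunflower arguments of \cite{FLV}.

\begin{lemma}\label{lemma:spread}
Let $V$ be a random subset of $\Omega$ with $|V|\le t$ and $\Pr(y\in V)\le\sqrt\tau$ for all $y$. Let $Z$ be a $\theta$-random set.
If $f$ is a nondecreasing function from the subsets of $\Omega$ to $[0,h]$, then
$$
 \E f(V)\le\E f(Z)+2h/J.
$$
\end{lemma}
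\begin{IEEEproof}
Let $V^{(1)},\dots,V^{(L)}$ be independent copies of $V$, independent of $Z$. Let $\mathcal D$ be the event that they are pairwise
disjoint. Two copies intersect with probability at most $t\sqrt\tau$, so $\mathcal D$ fails with probability at most $L^2t\sqrt\tau\le1/J$.

Condition on an outcome of the copies for which $\mathcal D$ holds. For each $i$ toss an independent coin that succeeds with probability
$\theta^{t-|V^{(i)}|}$. Let $\mathcal B_i$ be the event that this coin succeeds and $V^{(i)}\subset Z$. By disjointness, the events
$\mathcal B_i$ are independent, and each has probability $\theta^t$. Hence $\mathcal B_i$ is the first of them to occur with probability
$\pi_i=\theta^t(1-\theta^t)^{i-1}$, and in that case $f(Z)\ge f(V^{(i)})$. The numbers $\pi_i$ do not depend on the copies, so
$$
 \E f(Z)\ge\sum_{i=1}^L\pi_i\,\E\big[f(V^{(i)}){\bf 1}_{\mathcal D}\big]\ge\Big(\sum_{i=1}^L\pi_i\Big)\Big(\E f(V)-\frac hJ\Big).
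$$
Finally, $0\le1-\sum_i\pi_i\le e^{-L\theta^t}\le1/J$ and $\E f(V)\le h$, and the claim follows.
\end{IEEEproof}

\vspace*{.1in}
Let $X$ be a uniformly random codeword of $\cC$. Let $Z_1,\dots,Z_J$ be independent $\theta$-random sets, and put
$Y_j=Z_1\cup\dots\cup Z_j$, with $Y_0=\emptyset$. Choose $j$ uniformly from $\{0,\dots,J-1\}$ and let $Y=Y_j$.
These choices are independent of one another and of $\bfQ$. In expressions such as $I(X_U;X_V|X_Y)$ the sets are regarded as
fixed, and only $X$ is random. For a set $Q$ with clusters $U_i$ and tails $V_i$ define
$$
 \Lambda(Q,Y)=\sum_i I(X_{U_i};X_{V_i}\,|\,X_Y).
$$
This quantity measures the dependence that remains among the clusters once the symbols in $Y$ are known.

\begin{lemma}\label{lemma:indep}
We have $\E\,\Lambda(\bfQ,Y)\le\gamma^2$.
\end{lemma}
\begin{IEEEproof}
For a nonempty set $U$ let $a(U)$ be the probability that $U$ is a cluster of $\bfQ$. Since $|\bfQ|\le t$,
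$$
 \sum_U a(U)\le t,\qquad \sum_U p(U)\le2^t.
$$
If $a(U)>0$, let $V(U)$ be a random set, independent of $Y$, that is distributed as the tail of $U$ conditioned on $U$ being a cluster of $\bfQ$. Then
\begin{equation}\label{eq:sumU}
 \E\,\Lambda(\bfQ,Y)=\sum_{U:\,a(U)>0}a(U)\,\E\,I(X_U;X_{V(U)}\,|\,X_Y).
\end{equation}
Each mutual information in this sum lies in $[0,h]$. Therefore the sets $U$ with $a(U)<\sqrt\tau\,p(U)$ contribute at most
$2^t\sqrt\tau\,h\le h/J$.

Now let $a(U)\ge\sqrt\tau\,p(U)>0$. By Lemma~\ref{lemma:clusters}(b), a coordinate $y$ can lie in the tail of $U$ only if
$p(U\cup\{y\})<\tau p(U)$. For such a $y$,
$$
 \Pr(y\in V(U))\le\frac{p(U\cup\{y\})}{a(U)}\le\sqrt\tau.
$$
Fix $j$ and $Y_j$. The function $f(V)=I(X_U;X_V|X_{Y_j})$ is nondecreasing and takes values in $[0,h]$. We apply
Lemma~\ref{lemma:spread} to it with $Z=Z_{j+1}$, and then average over $Y_j$. This gives
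$$
 \E\,I(X_U;X_{V(U)}\,|\,X_{Y_j})\le\E H(X_U|X_{Y_j})-\E H(X_U|X_{Y_{j+1}})+2h/J.
$$
On averaging over $j$ the entropies telescope, and we obtain
$$
 \E\,I(X_U;X_{V(U)}\,|\,X_Y)\le H(X_U)/J+2h/J\le3h/J.
$$
Thus \eqref{eq:sumU} is at most $h/J+3th/J\le4th/J\le\gamma^2$.
\end{IEEEproof}

\vspace*{.1in}
We now define the hybrid word. Given $X$ and $Y$, let $X'$ be a uniformly random codeword among those that agree with $X$ on $Y$.
Let $\Pi$ be a random partition of $\Omega$. Choose $s\in[0,1]$ uniformly, and form a set $A$ by including each block of $\Pi$
independently with probability $s$. The triple $(\Pi,s,A)$ is independent of $(X,X',Y)$. Put
\begin{equation}\label{eq:W}
 W_x=\begin{cases}X'_x,&x\in A,\\ X_x,&x\notin A.\end{cases}
\end{equation}

\begin{lemma}\label{lemma:fool}
Suppose that $\Pr(\Pi\text{ splits }N(x))\le\gamma/t$ for every $x$. Then the tester rejects $W$ with probability at most $5\rho/32$.
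\end{lemma}
\begin{IEEEproof}
Fix a set $Q$ with $\Pr(\bfQ=Q)>0$. By Lemma~\ref{lemma:clusters}(a), the probability that $\Pi$ splits some cluster of $Q$ is at most $\gamma$.

Fix $Y$, $\Pi$, and $A$, and suppose that no cluster of $Q$ is split. Then both $Q\cap A$ and $Q\backslash A$ are unions of clusters.
By \eqref{eq:pinsker} and \eqref{eq:total}, the distance between the conditional distribution of $W_Q$ and the distribution of $X_Q$ is at most
$$
 \sqrt{I(X_{Q\cap A};X_{Q\backslash A}\,|\,X_Y)}\le\sqrt{\Lambda(Q,Y)}.
$$
Total variation distance is convex and at most 1. Averaging over $Y,\Pi,A$, we get
$\TV(W_Q,X_Q)\le\gamma+\E_Y\sqrt{\Lambda(Q,Y)}$. Jensen's inequality and Lemma~\ref{lemma:indep} now give
$\E_\bfQ\TV(W_\bfQ,X_\bfQ)\le2\gamma$. The word $X$ is rejected with probability at most $\rho/32$. By \eqref{eq:tv}, the word $W$ is
therefore rejected with probability at most $\rho/32+2\gamma q^t=5\rho/32$.
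\end{IEEEproof}

\begin{lemma}\label{lemma:far}
Suppose that $n\ge4/R$ and that the blocks of $\Pi$ always have size at most $\beta n$. Then $\Pr(d(W,\cC)\ge\eps n)\ge\rho/4$.
\end{lemma}
\begin{IEEEproof}
We have $\E|Y|\le J\theta n=Rn/8$, so $|Y|\le Rn/2$ with probability at least $3/4$. Fix such a set $Y$. It divides $\cC$ into at most
$q^{|Y|}$ classes of codewords that agree on $Y$. A class of size $c$ contributes $(c/|\cC|)(1/c)=1/|\cC|$ to the probability that $X=X'$.
This probability is therefore at most $q^{-Rn/2}\le1/4$. It follows that
$$
 \Pr(X\ne X')\ge9/16>1/2.
$$

Fix $X\ne X'$ and $\Pi$. Let $\Delta$ be the set of coordinates where $X$ and $X'$ differ, so that $\delta n\le|\Delta|\le n$ and
$d(W,X)=|A\cap\Delta|$. The values of $s$ such that
$$
 \big|\,s|\Delta|-\delta n/2\,\big|\le\rho n/2
$$
form an interval of length $\rho n/|\Delta|\ge\rho$. This interval lies in $[0,1]$ because $\rho<\delta$. For a fixed $s$ in it, the random variable
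$|A\cap\Delta|$ has mean $s|\Delta|$ and variance at most
$$
 \frac14\sum_{B\in\Pi}|B\cap\Delta|^2\le\frac{\beta n^2}4.
$$
By Chebyshev's inequality, it differs from its mean by $\rho n/2$ or more with probability at most $\beta/\rho^2=1/2$.

Altogether, with probability at least $\rho/4$ we have $|d(W,X)-\delta n/2|<\rho n$, that is,
$$
 \eps n<d(W,X)<(\delta-\eps)n.
$$
Every other codeword is at distance at least $\delta n$ from $X$, and hence at distance more than $\eps n$ from $W$.
\end{IEEEproof}

\vspace*{.05in}
{\em Remark 1:} The rate is used only to ensure that $X$ and $X'$ are often different, and the minimum distance only to make $W$ far
from the code. No step uses an algebraic structure on the code or on the alphabet.

\vspace*{.05in}
\begin{IEEEproof}[Proof of Theorem \ref{thm:structure}]
Property (b) was noted in Section~\ref{sec:testers}. From \eqref{eq:param} we read off, in turn,
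$$
 \log(1/\gamma)=O(t),\quad \log J=O(t),\quad\log(1/\theta)=O(t),\quad\log L=O(t^2),\quad\log(1/\tau)=O(t^2).
$$
Since $t=O(r)$, we can choose a constant $K\ge1$ such that $t\tau^{-t}\le2^{Kr^3}$ and $2^{-Kr}\le\gamma/t$. Now (a) follows from \eqref{eq:deg}.

Suppose that a random partition $\Pi$ violates (c), and form the word \eqref{eq:W}. By Lemma~\ref{lemma:far}, the tester rejects $W$
with probability at least $(\rho/4)(1-\rho/32)>\rho/5$. By Lemma~\ref{lemma:fool}, this probability is at most $5\rho/32<\rho/5$.
This contradiction proves (c).
\end{IEEEproof}

\section{Cyclic codes and group codes}\label{sec:groups}
In this section we show that several kinds of symmetry produce the partitions that Theorem~\ref{thm:structure} forbids.

\subsection{Notation}\label{subsec:notation}
Let $G$ be a finite group. We call $\cC$ a {\em $G$-code of index $b$} if $\Omega=G\times\{1,\dots,b\}$ and all the permutations
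$(x,i)\mapsto(gx,i)$, $g\in G$, preserve $\cC$. Equivalently, $G$ acts freely on the coordinates, by automorphisms of the code, with $b$ orbits.
For $G$ cyclic these are the quasi-cyclic codes of index $b$.

Suppose that $\cC$ is also an $(n,r)$ LTC with $n\ge4/R$, and take the sets $N(\cdot)$ of Theorem~\ref{thm:structure}. Put
$$
 D=2^{Kr^3},\qquad\lambda=2^{-Kr}.
$$
Let $S\subset G$ consist of the first components of the points of $N(1,1),\dots,N(1,b)$, together with their inverses. Then
\begin{equation}\label{eq:S}
 1\in S=S^{-1},\qquad|S|\le2bD,\qquad N(g,i)\subset gS\times\{1,\dots,b\}\quad\text{for all }g,i.
\end{equation}

\subsection{Preliminaries: From almost invariant sets to partitions}
The partition in the next proof is obtained by min-wise hashing \cite{Bro}.

\begin{lemma}\label{lemma:folner}
In the setting of Section~\ref{subsec:notation}, let $B\subset G$ be a nonempty set with $|S^2B|\le(1+\lambda)|B|$. Then
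$$
 b\,|S^2B|>\beta n.
$$
\end{lemma}
\begin{IEEEproof}
Let $F=SB$ and order the elements of $G$ uniformly at random. For $g\in G$ let $\phi(g)$ be the first element of $gF$. Let $\Pi$ be the
partition of $\Omega$ in which $(g,i)$ and $(g',i')$ lie in the same block if and only if $\phi(g)=\phi(g')$. If $\phi(g)=z$, then
$g\in zF^{-1}$. Hence every block has size at most $b|F|\le b|S^2B|$.

For $g\in G$ and $u\in S$ we have $gB\subset guF\subset gS^2B$, where the first inclusion uses $u^{-1}\in S$. So if the first element of
$gS^2B$ belongs to $gB$, then $\phi$ is constant on $gS$. This happens with probability $|B|/|S^2B|\ge1-\lambda$. By \eqref{eq:S},
each neighborhood is split with probability at most $\lambda$. Theorem~\ref{thm:structure}(c) shows that the bound $b|S^2B|$ on the size of
the blocks must exceed $\beta n$.
\end{IEEEproof}

\subsection{The abelian case}

\begin{theorem}\label{thm:abelian}
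There is a constant $K_1$ with the following property. If $G$ is abelian and a $G$-code of index $b$, linear or not, is an $(n,r)$ LTC, then
$$
 \log n\le b\,2^{K_1r^3}.
$$
\end{theorem}
\begin{IEEEproof}
Increasing $K_1$ if necessary, we may assume that $n\ge4/R$. Let $k=|S|$ and $m=\lceil20/\lambda^2\rceil$. Since $G$ is abelian,
$$
 |S^{2mk}|\le\binom{2mk+k}k\le(e(2m+1))^k\le(9m)^k.
$$
On the other hand, $(1+\lambda)^m\ge\binom m2\lambda^2>9m$. Therefore the inequality $|S^{2i+2}|>(1+\lambda)|S^{2i}|$ cannot hold for
all $i=0,\dots,mk-1$. Take an index $i$ for which it fails and let $B=S^{2i}$. Then
$$
 |S^2B|\le(1+\lambda)|B|,\qquad|S^2B|\le(9m)^k\le(200/\lambda^2)^{2bD}.
$$
Lemma~\ref{lemma:folner} gives
$$
 \log n\le\log(1/\beta)+\log b+2b\,2^{Kr^3}(8+2Kr),
$$
and the right-hand side is at most $b\,2^{K_1r^3}$ for a suitable constant $K_1$.
\end{IEEEproof}

\vspace*{.05in}
Taking $b=1$ and $G=\zz_n$, we obtain the answer to the question in the Introduction.

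\begin{corollary}\label{cor:cyclic}
If a cyclic code is an $(n,r)$ LTC, then $r=\Omega((\log\log n)^{1/3})$. In particular, over a fixed alphabet no good family of cyclic codes,
linear or nonlinear, is testable with a bounded number of queries.
\end{corollary}

\begin{example}
Good binary quasi-cyclic codes of index 2 exist \cite{Kas}. By Theorem~\ref{thm:abelian}, all their testers make $\Omega((\log\log n)^{1/3})$ queries.
The same bound holds for index at most $(\log n)^{1-c}$, for any fixed $c>0$. A good quasi-cyclic family that is testable with a bounded
number of queries must have index $\Omega(\log n)$.
\end{example}

\subsection{The solvable case}
We use the standard fact that every solvable group $\Gamma$ is amenable \cite[Ch.~4]{CC}. In F{\o}lner's form it says that for every finite set
$E\subset\Gamma$ and every $\eta>0$ there is a finite nonempty set $\Phi\subset\Gamma$ such that $|u\Phi\backslash\Phi|\le\eta|\Phi|$ for all $u\in E$.
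The idea of passing from a free solvable group to its finite quotients is due to Lubotzky and Weiss \cite{LW}.

\begin{theorem}\label{thm:solvable}
For all $r,b,\ell$ there is a number $n_0=n_0(r,b,\ell,q,R,\delta,\eps)$ with the following property. If $G$ is solvable of derived length at most $\ell$
and a $G$-code of index $b$ is an $(n,r)$ LTC, then $n\le n_0$.
\end{theorem}
\begin{IEEEproof}
Assume that $n\ge4/R$ and let $k=|S|$. Let $\Gamma$ be the free solvable group of derived length $\ell$ on $k$ generators, and let
$\pi:\Gamma\to G$ be a homomorphism that maps the generators onto $S$. Let $E$ be the set of products of two generators, so that $|E|\le k^2$ and
$\pi(E)=S^2$. Choose a set $\Phi$ as above with $\eta=\lambda/k^2$. Its size depends only on $k,\ell$, and $\lambda$.

Put $\mu(g)=|\Phi\cap\pi^{-1}(g)|$ and $B_j=\{g\in G:\mu(g)\ge j\}$ for $j\ge1$. Then $\sum_j|B_j|=|\Phi|$. For $u\in E$ we have
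$\mu(\pi(u)^{-1}g)=|u\Phi\cap\pi^{-1}(g)|$, and so
$$
 \sum_j|\pi(u)B_j\backslash B_j|=\sum_{g\in G}\max\{0,\ \mu(\pi(u)^{-1}g)-\mu(g)\}\le|u\Phi\backslash\Phi|\le\frac\lambda{k^2}|\Phi|.
$$
Summing over $u\in E$, we obtain $\sum_j|S^2B_j\backslash B_j|\le\lambda\sum_j|B_j|$. Hence some nonempty set $B_j$ satisfies
$|S^2B_j|\le(1+\lambda)|B_j|\le2|\Phi|$. Lemma~\ref{lemma:folner} gives $n<2b|\Phi|/\beta$. Since $k\le2bD$, the result follows.
\end{IEEEproof}

\begin{example}
Good binary codes that are invariant under the regular action of a dihedral group were constructed in \cite{BM}. Dihedral groups have derived length at most 2,
so no such family is testable with a bounded number of queries. The same holds for all metacyclic groups.
\end{example}

\subsection{Primitive groups}
Theorem~\ref{thm:structure} also applies to actions that are not free. Here we use the Sims conjecture, proved in \cite{CPSS} with the help of the
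classification of finite simple groups. It states that there is a function $\psi$ with the following property. If a point stabilizer $G_x$ of a finite primitive
permutation group has an orbit of length at most $D$ other than $\{x\}$, then $|G_x|\le\psi(D)$.

\begin{proposition}
Let $\cC$ be an $(n,r)$ LTC such that $\Aut(\cC)$ is primitive on the coordinates. Then $|\Aut(\cC)|\le cn$, where $c$ depends only on
$r,q,R,\delta,\eps$.
\end{proposition}
\begin{IEEEproof}
We may assume that $n\ge\max(4/R,1/\beta)$. Apply Theorem~\ref{thm:structure}(c) to the partition into single points. It shows that $N(x)\ne\{x\}$ for some $x$.
By parts (a) and (b), the set $N(x)\backslash\{x\}$ is invariant under the stabilizer of $x$ and has at most $2^{Kr^3}$ elements. So this stabilizer has order at most
$\psi(2^{Kr^3})$, and its index in $\Aut(\cC)$ is $n$.
\end{IEEEproof}

\vspace*{.05in}
{\em Remark 2:} For a doubly transitive group the Sims conjecture is not needed. In that case $N(x)\ne\{x\}$ forces $N(x)=\Omega$, and therefore
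$r=\Omega((\log n)^{1/3})$.

\section{Good cyclic codes with weaker testers}\label{sec:constr}
We finish with two constructions that show the limits of Corollary~\ref{cor:cyclic}. Both attach to a good LTC a fixed word that records
the shift. We start from the main theorem of \cite{DELLM}; see also \cite{PK}. There are positive constants $R_0,\delta_0,\kappa,r_0$ and binary
linear codes $\cC_0$ of unbounded length $n$, rate at least $R_0$, and distance at least $\delta_0n$, with a nonadaptive tester that reads $r_0$ symbols,
accepts all codewords, and rejects every word $w$ with probability at least $\kappa\,d(w,\cC_0)/n$.

Index the coordinates by $\zz_n$ and write $(\sigma^sw)_i=w_{i-s}$. For all large $n$ there is a word $z\in\{0,1\}^n$ such that
\begin{equation}\label{eq:z}
 d(z,\sigma^sz)\ge n/8\quad\text{for all }s\ne0.
\end{equation}
Indeed, for each $s\ne0$ there are at least $n/3$ disjoint pairs of the form $\{i,i+s\}$. A uniformly random $z$ takes different values on fewer than
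$n/8$ of these pairs with probability $e^{-\Omega(n)}$, and we take the union bound over $s$.

\begin{proposition}\label{prop:log}
There is a good family of cyclic codes over an alphabet of size 4 that is testable with $O(\log n)$ queries for every fixed $\eps>0$.
\end{proposition}
\begin{IEEEproof}
Regard a pair of binary words as one word over $\{0,1\}^2$, and let
$$
 \cC=\{(\sigma^sz,\sigma^sc):\ s\in\zz_n,\ c\in\cC_0\}.
$$
This code is cyclic and has rate at least $R_0/2$. By \eqref{eq:z}, its distance is at least $\min(\delta_0,1/8)\,n$.

Let $\eps'=\min(\eps/2,1/8)$. On input $(u,v)$ the tester reads $u$ at $\lceil\ln(10n)/\eps'\rceil$ independent uniformly random coordinates.
Call a shift $s$ {\em consistent} if $u$ agrees with $\sigma^sz$ at all of them. If no shift is consistent, the tester rejects. Otherwise it takes the first consistent $s$
and runs the tester of $\cC_0$ on $\sigma^{-s}v$. It repeats this last step a constant number of times, so that words at distance at least $\eps n/2$ from $\cC_0$ are rejected
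with probability at least $9/10$.

With probability at least $9/10$, every consistent shift satisfies $d(u,\sigma^sz)<\eps'n$. Assume that this is so. If $(u,v)\in\cC$, then by \eqref{eq:z} only the
true shift is consistent, and the tester accepts. If $d((u,v),\cC)\ge\eps n$, then $d(\sigma^{-s}v,\cC_0)\ge\eps n/2$ for every consistent $s$. In this case the overall
probability of rejection is at least $(9/10)^2>2/3$.
\end{IEEEproof}

\vspace*{.1in}
Thus the least number of queries for a good quaternary cyclic code lies between $\Omega((\log\log n)^{1/3})$ and $O(\log n)$.
The last proposition separates the nonlinear problem from the linear one treated in \cite{BSS}.

\begin{proposition}\label{prop:weak}
There is a good family of cyclic codes over an alphabet of size 8, each of which is the set of solutions of a system of constraints on a bounded number of coordinates.
Checking a random constraint therefore accepts every codeword and rejects every other word with positive probability.
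\end{proposition}
\begin{IEEEproof}
The code $\cC_0$ is defined by constraints on at most $r_0$ coordinates, namely those of its tester. Appending a zero coordinate if necessary, we may assume that $n$ is odd.
Call $s\in\zz_n$ a {\em seam} of a binary word $y$ if $y_s=y_{s-1}$. Since $n$ is odd, every binary word has a seam. Let $y^*=(0,1,0,1,\dots,1,0)$; its only seam is $0$. Put
$$
 \cC=\{(\sigma^sy^*,\sigma^sz,\sigma^sc):\ s\in\zz_n,\ c\in\cC_0\}.
$$
As before, this is a good family of cyclic codes. Impose the following constraints on a word $(y,u,v)$:

(i) for all $s\ne s'$, the coordinates $s$ and $s'$ are not both seams of $y$;

(ii) for all $s$ and $i$, if $s$ is a seam of $y$, then $y_s=0$ and $u_{s+i}=z_i$;

(iii) for all $s$ and each defining constraint of $\cC_0$, if $s$ is a seam of $y$, then $\sigma^{-s}v$ satisfies that constraint.

Each of them involves at most $\max(4,r_0+2)$ coordinates, and all of them hold on $\cC$. Conversely, let $(y,u,v)$ satisfy them. By (i), the word $y$ has exactly one seam $s$.
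Then (ii) gives $y=\sigma^sy^*$ and $u=\sigma^sz$, and (iii) gives $\sigma^{-s}v\in\cC_0$.
\end{IEEEproof}

\vspace*{.2in}
\begin{center}{\sc Appendix A: Inequalities for entropy}\end{center}

We collect the consequences of standard information inequalities \cite{CT} that are used in Section~\ref{sec:structure}. Let $X$ be a random word over $\Sigma$,
and let all the sets below be fixed subsets of $\Omega$. The quantity
$$
 I(X_U;X_V|X_Y)=H(X_U|X_Y)-H(X_U|X_{V\cup Y})
$$
lies between $0$ and $|U|\log q$, and it is nondecreasing in $V$.

Let $Q$ be the disjoint union of $U_1,\dots,U_k$, and let $V_i=U_{i+1}\cup\dots\cup U_k$. Suppose that $Q$ is also the disjoint union of $Q'$ and $Q''$, each of which is a union of
some of the $U_i$. Subadditivity of entropy and the chain rule give
\begin{equation}\label{eq:total}
 I(X_{Q'};X_{Q''}|X_Y)\le\sum_{i=1}^kH(X_{U_i}|X_Y)-H(X_Q|X_Y)=\sum_{i=1}^kI(X_{U_i};X_{V_i}|X_Y).
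\end{equation}

Finally, let $X'$ be a copy of $X$ that has the same restriction to $Y$ and is conditionally independent of $X$ given $X_Y$. Let $W_Q$ equal $X'$ on $Q'$ and $X$ on $Q''$.
Given a value of $X_Y$, the distribution of $W_Q$ is the product of the conditional distributions of $X_{Q'}$ and $X_{Q''}$. By Pinsker's inequality, its total variation
distance from the conditional distribution of $X_Q$ is at most the square root of the mutual information of $X_{Q'}$ and $X_{Q''}$ given that value.
Averaging over $X_Y$ and using Jensen's inequality, we obtain
\begin{equation}\label{eq:pinsker}
 \TV(W_Q,X_Q)\le\sqrt{I(X_{Q'};X_{Q''}|X_Y)}.
\end{equation}

\begin{thebibliography}{99}

\bibitem{ALWZ} R.~Alweiss, S.~Lovett, K.~Wu, and J.~Zhang, \emph{Improved bounds for the sunflower lemma}, Ann. of Math. \textbf{194} (2021), 795--815.

\bibitem{BSS} L.~Babai, A.~Shpilka, and D.~\v Stefankovi\v c, \emph{Locally testable cyclic codes}, IEEE Trans. Inform. Theory \textbf{51} (2005), 2849--2858.

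\bibitem{BM} L.~M.~J. Bazzi and S.~K. Mitter, \emph{Some randomized code constructions from group actions}, IEEE Trans. Inform. Theory \textbf{52} (2006), 3210--3219.

\bibitem{BenS} E.~Ben-Sasson and M.~Sudan, \emph{Limits on the rate of locally testable affine-invariant codes}, Proc. APPROX--RANDOM, 2011.

\bibitem{BV} E.~Ben-Sasson and M.~Viderman, \emph{Towards lower bounds on locally testable codes via density arguments}, Comput. Complexity \textbf{21} (2012), 267--309.

\bibitem{BG} A.~Bhattacharyya and S.~Gopi, \emph{Lower bounds for constant query affine-invariant LCCs and LTCs}, arXiv:1511.07558.

\bibitem{Bro} A.~Z. Broder, \emph{On the resemblance and containment of documents}, Proc. Compression and Complexity of Sequences, 1997.

\bibitem{CPSS} P.~J. Cameron, C.~E. Praeger, J.~Saxl, and G.~M. Seitz, \emph{On the Sims conjecture and distance transitive graphs}, Bull. London Math. Soc. \textbf{15} (1983), 499--506.

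\bibitem{CC} T.~Ceccherini-Silberstein and M.~Coornaert, \emph{Cellular automata and groups}, Springer, 2010.

\bibitem{CT} T.~M. Cover and J.~A. Thomas, \emph{Elements of information theory}, 2nd ed., Wiley, 2006.

\bibitem{DELLM} I.~Dinur, S.~Evra, R.~Livne, A.~Lubotzky, and S.~Mozes, \emph{Locally testable codes with constant rate, distance, and locality}, Proc. STOC, 2022; arXiv:2111.04808.

\bibitem{DK} I.~Dinur and T.~Kaufman, \emph{Dense locally testable codes cannot have constant rate and distance}, arXiv:1012.2738.

\bibitem{FLV} E.~Fischer, O.~Lachish, and Y.~Vasudev, \emph{Trading query complexity for sample-based testing and multi-testing scalability}, Proc. FOCS, 2015.

\bibitem{GS} O.~Goldreich and M.~Sudan, \emph{Locally testable codes and PCPs of almost-linear length}, J. ACM \textbf{53} (2006), 558--655.

\bibitem{HLSY} I.~Haviv, M.~Langberg, M.~Schwartz, and E.~Yaakobi, \emph{Non-linear cyclic codes that attain the Gilbert--Varshamov bound}, Proc. IEEE Int. Sympos. Inform. Theory, 2017.

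\bibitem{Kas} T.~Kasami, \emph{A Gilbert--Varshamov bound for quasi-cyclic codes of rate 1/2}, IEEE Trans. Inform. Theory \textbf{20} (1974), 679.

\bibitem{KW} T.~Kaufman and A.~Wigderson, \emph{Symmetric LDPC codes and local testing}, Combinatorica \textbf{36} (2016), no.~1.

\bibitem{KZ} A.~Kupavskii and D.~Zakharov, \emph{Spread approximations for forbidden intersections problems}, Adv. Math. \textbf{445} (2024).

\bibitem{LW} A.~Lubotzky and B.~Weiss, \emph{Groups and expanders}, Expanding graphs, DIMACS Ser. Discrete Math. Theoret. Comput. Sci., vol.~10, AMS, 1993, pp.~95--109.

\bibitem{Mon} A.~Montanari, \emph{Estimating random variables from random sparse observations}, European Trans. Telecommun. \textbf{19} (2008), 385--403.

\bibitem{PK} P.~Panteleev and G.~Kalachev, \emph{Asymptotically good quantum and locally testable classical LDPC codes}, Proc. STOC, 2022.

\bibitem{RT} P.~Raghavendra and N.~Tan, \emph{Approximating CSPs with global cardinality constraints using SDP hierarchies}, Proc. SODA, 2012.

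\end{thebibliography}

\end{document}
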